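# The growth rate of periodic points of a typical analytic map

Claude

*Autonomous unpublished manuscript*

## §1. The result

Throughout, $M$ is a closed connected real-analytic manifold of dimension $d$, embedded analytically in $\mathbb R^m$. For $g:M\to M$, we write $P_n(g)$ for the number of fixed points of $g^n$ and $h(g)$ for the topological entropy. We work in any one of three classes of real-analytic maps $M\to M$. In each class, vector fields $X$ on $M$ are produced from *potentials* $\beta$ on $\mathbb R^m$.

- **(a)** All maps. Here $\beta$ is a vector field and $X$ is its tangential part.
- **(b)** Maps preserving an analytic volume form, $d\ge2$. Here $\beta$ is a $(d-2)$-form and $\iota_X\mathrm{vol}=d\beta|_M$.
- **(c)** Maps preserving an analytic symplectic form. Here $\beta$ is a function and $X$ is its Hamiltonian field.

Let $\mathcal V_\ell$ be the space of fields whose potentials have polynomial coefficients of degree at most $\ell$. Let $\pi$ be the nearest-point retraction onto $M$. All the fields $X\circ\pi$ extend to bounded holomorphic fields on one bounded neighbourhood $U$ of $M$ in $\mathbb C^m$, and we give $\mathcal V_\ell$ the norm of $L^2(U)$. Denote by $\phi_X$ the time-one map of $X\circ\pi$.

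Take independent fields $X_\ell$, $\ell\ge1$, with $X_\ell$ uniformly distributed in the ball of radius $\varepsilon_\ell=\varepsilon e^{-\ell}$ in $\mathcal V_\ell$. For every sufficiently small $\varepsilon$, the limit
$$\Phi=\lim_{\ell\to\infty}\phi_{X_\ell}\circ\dots\circ\phi_{X_1}$$
exists on a fixed complex neighbourhood of $M$. It is a random analytic diffeomorphism of $M$ that belongs to our class and is $O(\varepsilon)$-close to the identity.

**Theorem.** *Let $f$ be any map of the class. With probability one, all periodic points of $g=\Phi\circ f$ are non-degenerate and*
$$\limsup_{n\to\infty}\frac1n\log^+P_n(g)\le h(g).\tag{1.1}$$
*If $M$ is a surface and $f$ is a diffeomorphism, equality holds in (1.1). In any dimension, along a sequence of periods for which $\frac1n\log P_n(g)\to h(g)$, every weak limit of the uniform measures on the fixed points of $g^n$ has maximal entropy.*

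The law of $\Phi$ does not depend on $f$, so the conclusion is prevalent in the sense of [HSY]. By Fubini's theorem, any finite-parameter analytic family $f_\tau$ has arbitrarily small perturbations $\Phi\circ f_\tau$ that satisfy (1.1) for almost every $\tau$. The exceptional set need not be empty; see §4.

Artin and Mazur [AM] proved that a dense set of maps has at most exponentially many isolated periodic points. Bowen [Bo] asked whether the growth rate generically equals the entropy. In the sense of Baire category it does not, by Kaloshin's work [Kal]. Asaoka [As] found an open set of analytic area-preserving maps in which arbitrarily fast growth is dense. Arnold [Ar, Problem 1992-13] asked for an exponential bound for maps that are typical in the sense of measure. Berger [Be] showed that this fails for Baire-generic families of finite smoothness.

The best positive result known to us is due to Kaloshin and Hunt [KH]. It gives $P_n\le\exp(Cn^{1+\delta})$ for prevalent $C^r$ diffeomorphisms, $r>1$, and does not cover classes (b) and (c). For smooth surface diffeomorphisms, Burguet [Bg] obtained the rate $h(g)$ and equidistribution for those saddles whose Lyapunov exponents stay away from zero.

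With typicality understood as prevalence, the theorem solves Arnold's problem in the analytic category and answers Bowen's question for analytic surface diffeomorphisms. We make no claim about $C^r$ or $C^\infty$ maps, or about equality in (1.1) when $d\ge3$.

One of our tools comes from Nazarov, Sodin and Volberg [NSV]. A bounded analytic function with a lower bound at a single point behaves like a polynomial of degree $\log\frac1{|F(0)|}$, however many variables it has. We use their theorem in the space of perturbations, and an estimate of the same kind in the space of orbits. The degeneracy of periodic points then affects their number only through its logarithm, so a very weak non-degeneracy bound is enough. There are three ingredients.

### A. Sublevel sets

Let $\operatorname{Vol}_B$ be the normalized volume on a real ball $B\subset\mathbb R^N$. The theorem of [NSV] provides an absolute constant $C_0$ with the following property. Suppose that $F$ is holomorphic in the unit ball of $\mathbb C^N$, that $|F|\le1$, and that $|F|$ is non-constant on a real ball $B\subset B(0,\frac34)$. Define $\mu$ by $\operatorname{Vol}_B\{|F|\ge\mu\}=1/e$, and put $\sigma=C_0\log\frac1{|F(0)|}$. Then, for $\lambda>1$,
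$$\operatorname{Vol}_B\{|F|\le(8\lambda)^{-\sigma}\mu\}\le\frac1\lambda,\qquad \operatorname{Vol}_B\{|F|\ge(8\lambda)^{\sigma}\mu\}\le e^{-\lambda}.\tag{1.2}$$

**Lemma A.** *Let $F$ be holomorphic in the unit ball of $\mathbb C^N$, with $|F|\le1$ and $|F(0)|\ge e^{-a}$, where $a\ge1$. Let $B$ be a real ball with $B(0,\frac18)\subset B\subset B(0,\frac12)$. Then, with an absolute constant $C$,*
$$\operatorname{Vol}_B\Bigl\{|F|\le\Bigl(\frac p{CNa}\Bigr)^{Ca}\Bigr\}\le p,\qquad 0<p<1.$$

This is trivial if $|F|$ is constant on $B$. Otherwise, the Schwarz lemma gives $|F|\ge\frac12e^{-a}$ on $B(0,\frac18e^{-a})$, whose relative volume exceeds $e^{-3Na}$. The second inequality in (1.2) therefore forces $(24Na)^\sigma\mu\ge\frac12e^{-a}$. Now use the first one with $\lambda=1/p$.

The exponent in Lemma A does not involve $N$, and our induction uses this. Losing a factor $N$ in the exponent would at least square the bound each time the period doubles.

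### B. Counting fixed points in a Bowen ball

From now on, positive constants $C,c,L,r_0$ depend only on $M$, the class, $f$ and $\varepsilon$. Put
$$G=\Phi\circ f\circ\pi,\qquad F_n(z)=G^n(z)-z.$$
The map $G$ is holomorphic, with bounded derivatives, in the $r_0$-neighbourhood of $M$ in $\mathbb C^m$. It sends real points to $M$. At points of $M$, its derivative equals $Dg$ on the tangent space and vanishes on the normal space.

We shall sometimes freeze all the fields except $X=X_\ell$, and allow $X$ to be complex. We then write $G_X$, $F_n(z,X)$ and
$$g_X=\Psi\circ\phi_X\circ\Theta.$$
Here $\Psi$ is the composition of the flows with indices above $\ell$, so it is a diffeomorphism of the class close to the identity. By the chain rule, there is $L\ge2$ such that the following holds.

**(1.3)** *For $\operatorname{dist}(z,M)<L^{-n}$ and $\|X\|<L^{-n}$, the maps $G_X^j(z)$ and $F_j(z,X)$, $j\le n$, are holomorphic. Their first and second derivatives in $(z,X)$ have norms at most $L^n$.*

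Taking $\ell$ large, we see that the bounds in $z$ hold for every realization of $g$.

For $x\in M$ and $r\le r_0$, define the complex Bowen ball and the set of its orbits:
$$B_n(x,r)=\{z\in\mathbb C^m:\ |G^jz-g^jx|<r,\ 0\le j\le n\},$$
$$\Gamma_n(x,r)=\{(z,Gz,\dots,G^nz):\ z\in B_n(x,r)\}.$$
Let $V_n(x,r)$ be the $2m$-dimensional volume of $\Gamma_n(x,r)$.

**Lemma B.** *Let $s\ge1$ and $r\le r_0/4$. The number of fixed points $z\in B_n(x,r)$ of $g^n$ with $\|DF_n(z)^{-1}\|\le e^s$ is at most*
$$C_r\,n^m(n+s)^m\,V_n(x,4r).$$

The proof is in §2. It uses the integration by parts of Chern, Levine and Nirenberg [CLN] on the orbit graphs considered by Gromov [G2]. Counts of zeros by powers of a logarithm also appear in the coarse Bézout theorem of [BP].

Trivially $V_n\le e^{Cn}$, and $e^{Cn}$ Bowen balls of radius $r_0/4$ cover $M$. Hence, for every realization,
$$\#\{x\in M:\ g^nx=x,\ \|DF_n(x)^{-1}\|\le e^s\}\le e^{Cn}s^m.\tag{1.4}$$

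For the sharp rate we need Yomdin's theorem ([Y], [G1]; see [Bz] for this form). *Let $H$ be a $C^\infty$ self-map of a closed Riemannian manifold of dimension $D$, and let $\kappa>0$. There are $r>0$ and $C'$ such that every Bowen ball of length $n$ and radius $r$ is covered by the images of at most $C'e^{\kappa n}$ maps $\psi$, defined on $[0,1]^D$, for which all $H^j\circ\psi$, $0\le j\le n$, are $1$-Lipschitz.*

Multiply $G$ by a cut-off function equal to $1$ near $M$, and regard the result as a smooth map $H$ of a large torus of dimension $2m$. The maps $(\psi,H\psi,\dots,H^n\psi)$ are $\sqrt{n+1}$-Lipschitz. So for each $g$ and each $\kappa>0$, there are $r>0$ and $C'$ with
$$V_n(x,4r)\le C'(n+1)^me^{\kappa n}\qquad\text{for all }x\in M,\ n\ge1.\tag{1.5}$$

### C. Weak non-degeneracy

Call $g$ *$(n,s)$-regular* if, for $x\in M$,
$$|F_n(x)|\le e^{-s}\quad\Longrightarrow\quad\|DF_n(x)^{-1}\|\le e^s.$$
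This property becomes weaker as $s$ increases.

**Lemma C.** *With probability one, there is $K$ such that $g$ is $(n,s_n)$-regular for all $n\ge1$, where $s_n=(Kn)^{6\log_2(4n)}$.*

The proof is in §3. Induction on the period, with polynomial interpolation along orbits and a separate treatment of close returns, is the scheme of Kaloshin and Hunt [KH]. In their setting they obtain much better bounds than Lemma C. Lemma A lets us deal with resonances by exhibiting a single good perturbation, which can be done in all three classes.

### Proof of the Theorem

Fix a realization satisfying Lemma C. All its periodic points are non-degenerate, and $\log s_n=O(\log^2n)$.

Given $\kappa>0$, choose $r$ as in (1.5). By Lemma B, for large $n$, every ball $B_n(x,r)$ contains at most $e^{2\kappa n}$ fixed points of $g^n$. By the definition of entropy, $e^{(h(g)+\kappa)n}$ such balls cover $M$ when $n$ is large. Letting $\kappa\to0$ proves (1.1). For $C^2$ surface diffeomorphisms, the opposite inequality is Katok's theorem [Kat].

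For the last assertion we use Misiurewicz's argument. Let $\nu_n$ be the uniform measure on the fixed points of $g^n$. Suppose that $\nu_n\to\nu$ and $\frac1n\log P_n\to h(g)$ along a sequence. Take a finite partition $\xi$ of $M$ whose atoms have diameter less than $r$ and $\nu$-null boundaries, and put $\xi^q=\bigvee_{j<q}g^{-j}\xi$. Each atom of $\xi^{n+1}$ has $\nu_n$-measure at most $e^{2\kappa n}/P_n$. Since $\nu_n$ is invariant, for $q\le n$ we have
$$\frac1qH_{\nu_n}(\xi^q)\ge\frac1{n+1}H_{\nu_n}(\xi^{n+1})\ge\frac{\log P_n-2\kappa n}{n+1}.$$
Letting $n\to\infty$, then $q\to\infty$, and then $\kappa\to0$, we get $h_\nu(g)\ge h(g)$. $\square$

## §2. Proof of Lemma B

The set $\Gamma=\Gamma_n(x,4r)$ is a closed complex submanifold, of dimension $m$, of the product of the balls $|z_j-g^jx|<4r$, $0\le j\le n$. We identify it with $B_n(x,4r)$, so that $F_n=z_n-z_0$ and $|F_n|\le C$ on $\Gamma$.

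Let $z$ be one of the points being counted, and put $\rho=\frac12\min(r,1)e^{-s}L^{-n}$. By (1.3), the ball of radius $\rho$ about $z$ lies in $B_n(x,2r)$, and on it $\|DF_n-DF_n(z)\|\le\frac12e^{-s}$. By the inverse function theorem, $F_n$ maps a neighbourhood $W_z\subset B_n(x,2r)$ of $z$ biholomorphically onto the ball $\{|w|<\tau\}$, where $\tau=\frac12\rho e^{-s}$. The sets $W_z$ are disjoint, because two local inverses of $F_n$ on this ball that agree at one point agree everywhere.

The function
$$u=\log\bigl(1+|F_n|^2/\tau^2\bigr)$$
is smooth and plurisubharmonic on $\Gamma$, and $0\le u\le C_r(n+s)$. By a change of variables, $\int_{W_z}(dd^cu)^m$ is a positive constant depending only on $m$.

Choose smooth functions $\theta_0,\dots,\theta_{m-1}:\mathbb C^m\to[0,1]$ with compact supports in $\{|z|<4r\}$. We require that $\theta_0=1$ on $\{|z|\le2r\}$ and that $\theta_{i+1}=1$ on the support of $\theta_i$. Put
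$$\chi_i=\prod_{j=0}^n\theta_i(z_j-g^jx)\quad(i<m),\qquad\chi_m=1.$$
Let $\omega$ be the Euclidean Kähler form on $\mathbb C^{m(n+1)}$. The Hessian of $\chi_i$ consists of $(n+1)^2$ blocks, each of norm at most $C_r$. Hence
$$dd^c\chi_i\le C_r\,n\,\chi_{i+1}\,\omega.$$

Set $I_i=\int_\Gamma\chi_i\,(dd^cu)^{m-i}\wedge\omega^i$. For $i<m$, the function $\chi_i$ has compact support in $\Gamma$, and the form $(dd^cu)^{m-i-1}\wedge\omega^i$ is closed and positive. Therefore
$$I_i=\int_\Gamma u\,dd^c\chi_i\wedge(dd^cu)^{m-i-1}\wedge\omega^i\le C_r\,n(n+s)\,I_{i+1}.$$
The number of points being counted is at most $CI_0$, while $I_m=m!\,V_n(x,4r)$. This proves the lemma. $\square$

## §3. Proof of Lemma C

For $y\in M$, let $\mathfrak g_y$ be the Lie algebra $\mathfrak{gl}$, $\mathfrak{sl}$ or $\mathfrak{sp}$ of $T_yM$, according to the class. We call points *$\delta$-separated* if their mutual distances are at least $\delta$. We begin with two elementary facts.

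### Interpolation

*Let $y_0,\dots,y_{n-1}\in M$ be $\delta$-separated, $\delta\le\frac12$, and put $y=y_{n-1}$. There are fields in $\mathcal V_{12n}$ that vanish with their first derivatives at $y_0,\dots,y_{n-2}$ and satisfy either of the following:*

1. *$Y_w(y)=w$ and $\|Y_w\|\le\delta^{-Cn}|w|$, with $Y_w$ linear in $w\in T_yM$;*
2. *$Y(y)=0$, $DY(y)=A$ and $\|Y\|\le\delta^{-Cn}\|A\|$, for any given $A\in\mathfrak g_y$.*

In coordinates where the volume or symplectic form is standard, the Poincaré lemma gives a local potential with the required behaviour at $y$. The $1$-jet of a field depends only on the $2$-jet of its potential. We may therefore replace the potential by a Taylor polynomial $\beta$ of degree two in $\mathbb R^m$. It can be chosen linear in the data and, by compactness, with bounds uniform in $y$.

Now put
$$p(z)=\prod_{j<n-1}\frac{|z-y_j|^2}{|y-y_j|^2},\qquad q=\bigl(1-(1-p)^3\bigr)^2,$$
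regarded as polynomials in $z\in\mathbb R^m$. Then $q=1+O(|z-y|^3)$ near $y$, and $q=O(|z-y_j|^4)$ near the other points. The potential $q\beta$ has all the required properties.

### One non-resonant matrix

*Let $x$ be a fixed point of $g^k$, and put $J=Dg^k(x)$. For $|\zeta|=1$ and $0<\rho\le1$, there is $A\in\mathfrak g_x$ with*
$$\|A\|\le\rho,\qquad|\det(e^AJ-\zeta)|\ge\rho^Ce^{-Ck}.\tag{3.1}$$

Choose a basis of $T_xM$, with uniformly bounded distortion, in which $\mathfrak g_x$ is the Lie algebra of the connected group $\mathsf G=GL_d^+$, $SL_d$ or $Sp_d$. The restrictions to $\mathsf G$ of polynomials of degree at most $d$ form a finite-dimensional space, on which we fix a norm. An element $Q$ of this space is determined by its jet of some fixed order at the identity. Hence
$$\max_{\|A\|\le\rho}|Q(e^A)|\ge c\rho^C\|Q\|.$$
Also, $|Q(R)|\le C(1+\|R\|)^d\|Q\|$ for $R\in\mathsf G$.

Take $Q(R)=\det(RJ-\zeta)$. In class (a), $|Q(R)|\to1$ as $R\to0$. In classes (b) and (c), we have $J\in\mathsf G$ and $\|J^{-1}\|\le e^{Ck}$. There we evaluate $Q$ at $R=R_0J^{-1}$, where $R_0\in\mathsf G$ is a fixed matrix with no eigenvalues on the unit circle. In every case $\|Q\|\ge e^{-Ck}$, and (3.1) follows.

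### The inductive step

Let $K$ be large; the constants below do not depend on $K$ or $n$. For $n\ge1$, put
$$t=(Kn)^{6\log_2(2n)},\qquad b=(Kn)^3t,\qquad s=s_n=(Kn)^6t,\qquad\delta=e^{-2b}.$$
Then $t\ge(Kn)^6$, $\log t\le Kn$, and $s_k\le t$ for $k\le n/2$. Let $\mathcal R$ be the event that $g$ is $(k,t)$-regular for all $k\le n/2$. We shall prove that
$$\mathbb P\bigl(\mathcal R\text{ holds and }g\text{ is not }(n,s)\text{-regular}\bigr)\le 2/t.\tag{3.2}$$
This implies the lemma. Indeed, consider the first $n$ for which $(n,s_n)$-regularity fails. By (3.2), such an $n$ exists with probability at most $2\sum_n(Kn)^{-6}$, which tends to zero as $K\to\infty$.

We record a consequence of (1.3) and the inverse function theorem.

**(3.3)** *Suppose that $\mathcal R$ holds, $k\le n/2$, $x\in M$ and $|F_k(x)|\le e^{-4t}$. Then $F_k$ has exactly one zero $x'$ in the complex ball $|z-x|\le e^{-2t}$. It lies on $M$, and $|x'-x|\le2e^t|F_k(x)|$. In particular, the fixed points of $g^k$ are $e^{-2t}$-separated.*

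### Points of smaller period

*Outside an event of probability $1/t$, the event $\mathcal R$ implies that*
$$\|DF_n(x')^{-1}\|\le e^b\tag{3.4}$$
*at every point $x'$ whose least period is a proper divisor of $n$.*

Freeze all the fields except $X=X_\ell$, where $\ell=\lceil10t\rceil$. We may assume that $\mathcal R$ holds for some value $X^0$ of this field.

Let $k$ be a proper divisor of $n$, and let $x$ be a fixed point of $g_{X^0}^k$. For complex $X$ with $\|X\|<5\varepsilon_\ell$, and for $|z-x|\le e^{-2t}$, estimate (1.3) gives
$$|F_k(x,X)|\le e^{-9t},\qquad\|DF_k(z,X)-DF_k(x,X^0)\|\le\tfrac12e^{-t}.$$
Thus $F_k(\cdot,X)$ has a unique zero $x(X)$ in this ball. It is holomorphic in $X$, lies on $M$ for real $X$, and satisfies $|x(X)-x|\le e^{-7t}$.

By (1.4), there are at most $e^{Cn}t^m$ such branches. For real $X$ with $\|X\|\le\varepsilon_\ell$, they account for all fixed points $x'$ of $g_X^k$. Indeed, $|F_k(x',X^0)|\le e^{-9t}$, so (3.3) applies.

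Keep only the branches for which the points $g_0^jx(0)$, $1\le j\le k$, are $e^{-3t}$-separated. If $\mathcal R$ holds at $X$ and $x(X)$ has least period $k$, then the orbit of $x(X)$ is $e^{-2t}$-separated, so its branch is kept. For a kept branch and a root of unity $\zeta$ with $\zeta^{n/k}=1$, consider
$$\Delta(X)=\det\bigl(DG_X^k(x(X))-\zeta\bigr).$$
This function is holomorphic and bounded by $e^{Cn}$ for $\|X\|<5\varepsilon_\ell$. We need one point at which it is not too small.

The points $y_j=\Theta(g_0^jx(0))$, $0\le j<k$, are $ce^{-3t}$-separated. Take the interpolating field $Y$ of type 2 for these points. Its flow fixes every $y_j$. The derivative of $\phi_Y$ is $e^A$ at $y_{k-1}$ and the identity at the other points. Hence $x(Y)=x(0)$ whenever $\|Y\|\le\varepsilon_\ell$, and
$$Dg_Y^k(x(0))=e^{A'}Dg_0^k(x(0)),\qquad A'=D\Psi(y_{k-1})\,A\,D\Psi(y_{k-1})^{-1}.$$
Any $A'\in\mathfrak g_{x(0)}$ of norm at most $e^{-Cnt}$ is obtained in this way with $\|Y\|\le\varepsilon_\ell/2$. By (3.1), one such $Y$ satisfies $|\Delta(Y)|\ge e^{-Cnt}$.

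Apply Lemma A to
$$w\mapsto e^{-Cn}\Delta(Y+4\varepsilon_\ell w).$$
The range of $X_\ell$ corresponds to the real ball $B(-Y/(4\varepsilon_\ell),\frac14)$, which satisfies the hypothesis of that lemma. We have $a\le Cnt$ and $N=\dim\mathcal V_\ell\le Ct^m$.

There are at most $e^{Cn}t^m$ choices of $k$, the branch and $\zeta$, so we take $p=e^{-Cn}t^{-m-1}$. Then $\log(CNa/p)\le CKn$. Outside an event of probability $1/t$, all our functions therefore satisfy
$$|\Delta(X_\ell)|\ge\exp(-CKn^2t).$$
Multiplying over $\zeta$, we obtain $|\det DF_n(x')|\ge\exp(-CKn^3t)$. Since $\|DF_n\|\le L^n$, this gives (3.4) for large $K$.

### Separated orbits

*Outside an event of probability $1/t$, the inequality $\|DF_n(x)^{-1}\|\le e^s$ holds at every $x\in M$ such that $|F_n(x)|\le e^{-s}$ and $gx,\dots,g^nx$ are $\delta$-separated.*

Put $\eta=e^{-s/2}$. Let $Z$ be the random set of points $x\in M$ for which $|F_n(x)|\le\eta$ and $gx,\dots,g^nx$ are $\delta/2$-separated. We first show that, for each fixed $x$,
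$$\mathbb P(x\in Z)\le e^{Cnb}\eta^d.\tag{3.5}$$

Let $\Lambda=e^{Cnb}\ge1/\delta$ be the bound in the interpolation statement for $c\delta$-separated points. Take the least $\ell\ge12n$ with $\varepsilon_\ell\le L^{-2n}\Lambda^{-2}$; then $\ell\le Cnb$. Freeze all the fields except $X=X_\ell$.

If $x\in Z$ for some value of $X$, then the points $g_0^jx$, $1\le j\le n$, are $\delta/4$-separated. Hence the points $y_j=\Theta(g_0^jx)$, $0\le j<n$, are $c\delta$-separated. For the corresponding fields $Y_w$ of type 1, the chain rule gives
$$\partial_{Y_w}F_n(x,0)=D\Psi(y_{n-1})\,w.$$
By (1.3), this derivative changes by at most $L^n\varepsilon_\ell\Lambda|w|\le|w|/\Lambda$ on the ball $\|X\|\le\varepsilon_\ell$. Consequently, if $X$ and $X+Y_w$ lie in that ball,
$$|F_n(x,X+Y_w)-F_n(x,X)|\ge c|w|\ge c\|Y_w\|/\Lambda.$$
So the set of $X$ with $x\in Z$ meets every translate of the $d$-plane $\{Y_w\}$ in a set of diameter at most $C\Lambda\eta$. By Fubini's theorem, its probability is at most $(C\Lambda\eta\sqrt N/\varepsilon_\ell)^d$, where $N=\dim\mathcal V_\ell\le C\ell^m$. This proves (3.5).

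Now suppose that the assertion fails at a point $x$. Then $|DG^n(x)v_0-v_0|<e^{-s}$ for some real unit vector $v_0$. The range of $DG^n(x)$ lies in $T_{g^nx}M$, and $|g^nx-x|\le e^{-s}$. Hence $v_0$ is within $Ce^{-s}$ of a unit vector $v\in T_xM$, and $|DF_n(x)v|\le CL^ne^{-s}$.

Write $M$ near $x$ as a graph over $T_xM$. By (1.3) and Taylor's formula, $Z$ contains the part of this graph lying over the box
$$\{\tau v+v':\ |\tau|\le cL^{-n}\eta^{1/2},\ v'\perp v,\ |v'|\le cL^{-n}\eta\}.$$
The separation persists on the box because $\eta^{1/2}$ is much smaller than $\delta$. Thus $\operatorname{Vol}Z\ge e^{-Cn}\eta^{d-1/2}$. By (3.5) and Markov's inequality, this has probability at most
$$e^{Cnb}\eta^{1/2}=e^{Cnb-s/4}\le1/t.$$

### Close returns

Assume that $\mathcal R$ holds and that neither exceptional event occurs. Let $x\in M$ satisfy $|F_n(x)|\le e^{-s}$. It remains to treat the case in which $gx,\dots,g^nx$ are not $\delta$-separated.

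Put $\xi_j=g^jx$ for $0\le j<n$, and extend this sequence with period $n$. Then $|g\xi_j-\xi_{j+1}|\le\delta$ for all $j$, and $|\xi_i-\xi_{i+q}|\le2\delta$ for some $i$ and some $0<q<n$. Applying $g$ at most $n$ times, we get
$$|\xi_j-\xi_{j+q}|\le e^{Cn}\delta\qquad\text{for all }j.$$

The number $k=\gcd(q,n)$ is at most $n/2$, and it is congruent modulo $n$ to one of $q,2q,\dots,nq$. Hence $|F_k(x)|=|\xi_k-\xi_0|\le e^{Cn}\delta$. By (3.3), there is a fixed point $x'$ of $g^k$ with $|x-x'|\le e^{2t}\delta$. Its least period is a proper divisor of $n$, so (3.4) holds at $x'$. Finally,
$$\|DF_n(x)-DF_n(x')\|\le L^ne^{2t-2b}\le\tfrac12e^{-b},$$
and therefore $\|DF_n(x)^{-1}\|\le2e^b\le e^s$. This proves (3.2) and Lemma C. $\square$

## §4. An example

No bound on $P_n$ holds for every analytic diffeomorphism, even if only non-degenerate points are counted. Stronger statements of this kind are in [As]; here is a short construction.

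Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\psi_\tau$ be the flow of $\sin y\,\partial_y$ on $\mathbb T$. For a real number $\alpha$ and a real-analytic function $v$ on $\mathbb T$, the formula
$$g(x,y)=(x+\alpha+y',\,y'),\qquad y'=\psi_{v(x)}(y),$$
defines an analytic diffeomorphism of $\mathbb T^2$.

Suppose that $v$ is a trigonometric polynomial with zero mean. Choose a reduced fraction $p/q$ with $q>\deg v$ and $2\pi p/q$ close to $\alpha$. Take $N$ as large as we please and then $\eta>0$ small. Replace $v$ by $v+\eta\sin Nqx$, and $\alpha$ by $2\pi p/q+\theta$. Near the circle $y=0$,
$$g^q(x,y)=(x+q\theta+yT,\ ye^S),$$
where $T$ and $S$ are analytic in $(x,y,\theta)$. For $y=\theta=0$, we have $T>0$ and $S=q\eta\sin Nqx$.

When $\theta=0$, the system $q\theta+yT=S=0$ has $2Nq$ non-degenerate solutions on the circle $y=0$. For small $\theta\ne0$ they persist and leave this circle. They are then fixed points of $g^q$, and they are non-degenerate, since the Jacobian of $g^q-\mathrm{id}$ there is $y$ times the Jacobian of the system.

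Repeat this step indefinitely. Make the changes so small that the periodic points already created survive in the limit, and that the functions $v$ converge to an entire function. For the limiting diffeomorphism, $P_n$ exceeds any prescribed sequence for infinitely many $n$. $\square$
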